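\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{examples}[thm]{Examples}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\B}{\mathbb B}
\newcommand{\an}{\mathcal O}\newcommand{\I}{\mathcal I}\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}\newcommand{\m}{\mathfrak m}\newcommand{\eps}{\varepsilon}
\newcommand{\edim}{\operatorname{edim}}

\begin{document}
\title[The Grauert--Morrey theorem without coherence]{The Grauert--Morrey theorem without coherence: The embedding problem for real analytic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Morrey and Grauert showed in 1958 that real analytic manifolds embed analytically in Euclidean spaces. Their theorem was later extended, by way of Stein complexifications, to singular spaces that carry a coherent structure. A general real analytic variety carries no such structure.

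We prove that none is needed: a real analytic variety is isomorphic to a closed analytic subset of some $\R^q$ if and only if the dimensions of its Zariski tangent spaces are bounded. If the variety has dimension $n$ and $N$ is such a bound, one can take $q=\max\{2n+1,n+N-1\}$. With no bound, there is still a proper injective analytic map to $\R^{2n+1}$. The embedding criterion holds for all spaces locally defined by arbitrary sheaves of ideals of analytic functions. As an application, Theorems A and B hold on these spaces for all sheaves of finite type.
\end{abstract}
\maketitle

\section{Introduction}

Let $Z$ be an analytic subset of an open set $\Omega\subset\R^m$, and endow it with the sheaf of functions that are locally restrictions of analytic functions on $\Omega$. A \emph{real analytic variety} is a Hausdorff, second countable ringed space $(X,\an_X)$ that is locally isomorphic to such sets. Coherence is not assumed. The \emph{embedding dimension} $\edim_pX$ at $p\in X$ is the dimension of the Zariski tangent space $T_pX:=(\m_p/\m_p^2)^*$. For an analytic subset of $\R^q$ it never exceeds $q$. Our subject is the converse.

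\begin{prob}\label{prob}
Is every real analytic variety of bounded embedding dimension isomorphic to a closed analytic subset of a Euclidean space?
\end{prob}

For manifolds the answer is due to Morrey \cite{M} in the compact case and to Grauert \cite{G} in general. The embedding problem for singular spaces was studied by Tognoli and his collaborators \cite{T1,TT,T2,ABT}, see also \cite{GMT}. Following Tognoli, one distinguishes three types of varieties \cite[Introduction]{ABF}. The first consists of the coherent ones. The second consists of the non-coherent varieties that still \emph{carry a coherent structure}: they are reductions of spaces locally defined by coherent sheaves of ideals. The umbrellas of Whitney and Cartan are of this type. For these two types the problem has long been solved.

\begin{thm}[Tognoli--Tomassini \cite{TT}, Acquistapace--Broglia--Tognoli \cite{ABT}]
A real analytic space that is locally defined by coherent sheaves of ideals and has bounded embedding dimension admits a closed embedding in a Euclidean space.
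\end{thm}

The method is to complexify the space and to take a Stein neighborhood of its real part. It does not reach the varieties of the third type, which carry no coherent structure and so have no complexification. These occur already among compact surfaces, whose singular points need not lie in any analytic curve \cite{L}. To our knowledge Problem \ref{prob} has remained open for the third type, even in the compact case.

It is natural to try to glue the ambient spaces of the charts into a manifold. The difficulty is that changes of coordinates need not extend to these ambient spaces. Consider Cartan's umbrella $C:=\{w=0\}\subset\R^3$, where $w:=z(x^2+y^2)-x^3$, and put $P:=x^2+y^2+(z-1)^2$. Near $a:=(0,0,1)$ the set $C$ is the $z$-axis, so $x/P$, with value $0$ at $a$, is analytic on $C$. Suppose it has an analytic extension $G$ to a neighborhood of $C$. Then $x-PG$ is a multiple of $w$ at the origin and, by the identity principle on the complex surface $\{w=0\}$, along the whole axis. This is absurd, as $P$ and $w$ vanish to order two at $a$. Fernando and Ghiloni \cite{FG} proved that \emph{every} non-coherent analytic set $Z\subset\Omega$ has analytic functions with no analytic extension to $\Omega$.

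In spite of this, Problem \ref{prob} has an affirmative answer.

\begin{thm}\label{main1}
A real analytic variety is isomorphic to a closed analytic subset of a Euclidean space if and only if its embedding dimension is bounded.
\end{thm}

The next statement controls the dimension of the target and needs no bound on the embedding dimension. Neither of its two numerical bounds can be improved in general (Examples \ref{sharp}).

\begin{thm}\label{main2}
Let $X$ be a real analytic variety of dimension $n$ and let $q\geq2n+1$. There is a proper injective analytic map $X\to\R^q$ that is an immersion at each point $p$ with $\edim_pX\leq q-n+1$. In particular, if $\edim_pX\leq N$ for all $p$, then $X$ is isomorphic to a closed analytic subset of $\R^q$ for $q=\max\{2n+1,n+N-1\}$.
\end{thm}

We work in a larger category. Let $\Omega\subset\R^m$ be open, let $\I\subset\an_\Omega$ be an \emph{arbitrary} sheaf of ideals and let $Z$ be the support of $\an_\Omega/\I$, which is closed in $\Omega$. We call $(Z,(\an_\Omega/\I)|_Z)$ a \emph{local model}. An \emph{$\omega$-space} is a Hausdorff, second countable $\R$-ringed space that is locally isomorphic to local models. Varieties and non-reduced analytic spaces are $\omega$-spaces. So are the spaces obtained by gluing locally closed semianalytic or subanalytic sets by analytic isomorphisms.

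\begin{thm}\label{main3}
Let $X$ be an $\omega$-space.
\begin{itemize}
\item[(i)] If its embedding dimension is bounded, $X$ has a closed embedding in some $\R^q$.
\item[(ii)] In any case there is an injective analytic immersion $F:X\to\ell^2$ such that $\|F\|^2$ is a proper function.
\end{itemize}
\end{thm}

Let us describe the main point. If a closed set $K$ lies in a chart $A$, an analytic function defined near $K$ may extend neither to $A$ nor to a neighborhood of $K$ in the ambient space. We show that it is always the \emph{sum} of a function of each kind. We apply this to the change of coordinates between two charts, and we replace each chart by the graph of the summands that are defined on the whole chart. The new change of coordinates does extend to the ambient spaces, which can then be glued. Reading the failure of extension in the cohomology of the sheaf of ideals, and re-embedding a set as the graph of a non-extendable function, are devices that also appear in \cite[\S6]{FG}. There they produce models that have no global equations.

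\subsection*{Structure of the article}
Section \ref{s2} fixes the terminology. In Section \ref{s3} we prove the splitting just described, and in Section \ref{s4} we use it to construct ambient manifolds. Section \ref{s5} prepares the limit process needed when the embedding dimension is unbounded. The proofs of the main results are completed in Section \ref{s6}. In Section \ref{s7} we obtain Theorems A and B on $\omega$-spaces. A reader who only wants the solution of Problem \ref{prob} can stop at the end of Section \ref{s4}.

\section{Analytic maps on $\omega$-spaces}\label{s2}

Manifolds are Hausdorff, second countable and pure dimensional, but possibly disconnected. We use the following classical results.
\begin{itemize}
\item[(G)] A real analytic manifold has a closed analytic embedding in some $\R^q$ \cite{G}.
\item[(B)] $H^k(\Omega,\an_\Omega)=0$ for each open set $\Omega\subset\R^m$ and each $k\geq1$ \cite{C,G}.
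\item[(WB)] A real analytic manifold $M$ is a closed subset of a complex manifold in which it looks locally like $\R^D\subset\C^D$. The identity of $M$ extends to a biholomorphism between neighborhoods of $M$ in any two such complexifications \cite{WB}.
\end{itemize}

\subsection{Maps to Euclidean spaces}\label{calc}
An $\omega$-space $X$ is locally compact, $\sigma$-compact and metrizable. Its stalks are noetherian local rings with residue field $\R$. Taking values, a tuple $f\in\an(X)^m$ gives a continuous map $X\to\R^m$. If $G$ is analytic on an open set $V\subset\R^m$, we define $G(f)\in\an(f^{-1}(V))$ by lifting $f$ locally to the ambient space of a chart and composing with $G$.

By Krull's intersection theorem, only one local homomorphism of $\R$-algebras $\an_{\R^m,f(p)}\to\an_{X,p}$ sends the coordinates to the germs of the $f_i$. Hence $G(f)$ does not depend on the choices, and tuples are the same as morphisms $X\to\R^m$. We call morphisms \emph{analytic maps}. An equality between analytic maps on an open set is always meant as an equality of morphisms.

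An analytic map $f$ from $X$ to a manifold is an \emph{immersion at $p$} if $d_pf$ is injective on $T_pX$. It is an \emph{embedding} if it is an immersion at all points and a homeomorphism onto its image. It is a \emph{closed embedding} if, in addition, the image is closed.

\begin{lem}\label{local}
Let $f:X\to\R^m$ be an immersion at $p$. Then $\an_{\R^m,f(p)}\to\an_{X,p}$ is surjective and $f$ is an embedding on a neighborhood of $p$. If $X$ is a variety, $f$ maps a neighborhood of $p$ onto an analytic subset of an open set.
\end{lem}
\begin{proof}
Assume that $X$ is the local model given by $\I\subset\an_\Omega$, with coordinates $x$, and lift $f$ to $\tilde f$ near $p$. Choose a finite tuple $h$ of sections of $\I$ near $p$ with $\ker d_ph=T_pX$. Then $(\tilde f,h)$ embeds a neighborhood of $p$ in $\Omega$ as a submanifold, and it has an analytic left inverse $\Lambda$. Its restriction to $X$ is $(f,0)$, so $x=\Lambda(f,0)$ on $X$ near $p$. All the assertions follow.
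\end{proof}

In particular, a neighborhood of $p$ embeds in $\R^e$ with $e=\edim_pX$. So the embedding dimension is upper semicontinuous, and bounded on compact sets.

The image of an embedding $f:X\to\R^m$ is locally compact, hence closed in some open set $\Omega$. By Lemma \ref{local}, $f$ identifies $X$ with the local model given by the kernel of $\an_\Omega\to f_*\an_X$. If $X$ is a variety, $f$ is an isomorphism onto an analytic subset of $\Omega$.

\subsection{Maps to Hilbert space}\label{hilb}
We regard $\C^m\subset\C^{m+1}\subset\ell^2_\C$ by appending zeros. A holomorphic map is called \emph{real} if it takes real points to real points. A sequence $F=(F_i)_{i\geq1}$ in $\an(X)$ is an \emph{analytic map to $\ell^2$} if each point has a neighborhood $U$ on which $F_i=\Phi_i(z)$ for all $i$. Here $z\in\an(U)^m$, and $\Phi=(\Phi_i)$ is a real holomorphic map from a neighborhood of $z(U)$ in $\C^m$ to $\ell^2_\C$. We say that $F$ is an \emph{immersion} if the forms $d_pF_i$ span $T_p^*X$ for each $p$.

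Two such maps $F=\Phi(z)$ and $F'=\Phi'(z')$ have a scalar product $\langle F,F'\rangle\in\an(X)$. It is obtained locally by substituting $(z,z')$ in $\sum_i\Phi_i(\zeta)\Phi_i'(\zeta')$. This series converges locally uniformly, so the class of $\langle F,F'\rangle$ in the finite dimensional space $\an_{X,p}/\m_p^k$ is the limit of the classes of $\sum_{i\leq j}F_iF_i'$. By Krull's theorem the definition is independent of the presentations. Thus $\|F\|^2$ and $\langle c,F\rangle$, for $c\in\ell^2$, belong to $\an(X)$.

\section{Splitting of analytic functions}\label{s3}

This section is devoted to the following substitute for the extension of analytic functions.

\begin{thm}\label{split}
Let $x:A\to\R^a$ be an embedding of an $\omega$-space, let $K\subset A$ be closed and let $\phi$ be a section of $\an_A$ on a neighborhood of $K$. There exist $u\in\an(A)$ and an analytic function $G$ on a neighborhood of $x(K)$ in $\R^a$ such that $\phi=u+G(x)$ near $K$.
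\end{thm}

It rests on a vanishing lemma in which no finiteness is required of the sheaf. If $\F$ is a sheaf and $Z$ is an open or closed set, $\F_Z$ denotes the restriction of $\F$ to $Z$ extended by zero. The general facts on sheaves that we use can be found in \cite[Ch.\,II--III]{KS}.

\begin{lem}\label{van}
Let $X$ be an $\omega$-space and let $\F$ be any sheaf of $\an_X$-modules. Then $H^k(X,\F)=0$ for each $k\geq2$.
\end{lem}
\begin{proof}
Let $V\subset\R^m$ be open and let $k\geq2$. For each compact $L\subset V$ we have the exact sequence
\[
H^{k-1}(V\setminus L,\an)\to H^k_L(V,\an)\to H^k(V,\an),
\]
whose outer terms vanish by (B). Passing to the limit over $L$ gives $H^k_c(V,\an)=0$.

We claim: \emph{$H^k_c(V,\mathcal G)=0$ for every $\an_V$-module $\mathcal G$ and every $k\geq2$.} For $k>m$ this is true of all abelian sheaves, and we argue by descending induction. The local sections of $\mathcal G$ give an exact sequence of $\an_V$-modules
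\[
0\to\mathcal K\to\mathcal P\to\mathcal G\to0,\qquad \mathcal P=\bigoplus_j(\an_V)_{V_j},
\]
for some family of open sets $V_j\subset V$. Cohomology with compact supports commutes with direct sums, so $H^k_c(V,\mathcal P)=\bigoplus_jH^k_c(V_j,\an)=0$. Hence $H^k_c(V,\mathcal G)$ injects into $H^{k+1}_c(V,\mathcal K)$, which is zero by induction. This proves the claim.

Applying the claim to direct images from local models, we get $H^2_c(U,\F)=0$ for each open set $U\subset X$ contained in a chart. Take an exact sequence $0\to\F\to\mathcal S^0\to\mathcal S^1\to0$ with $\mathcal S^0$ flabby. Then $H^1_c(U,\mathcal S^1)=0$ for all these $U$, so $\mathcal S^1$ is c-soft on each chart. As c-softness is a local property, $\mathcal S^1$ is c-soft. Since $X$ is locally compact and $\sigma$-compact, $\mathcal S^1$ is acyclic. Therefore $H^k(X,\F)=H^{k-1}(X,\mathcal S^1)=0$ for $k\geq2$.
\end{proof}

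\begin{proof}[Proof of Theorem \ref{split}]
Identify $A$ with a local model given by $\I\subset\an:=\an_\Omega$. Put $\mathcal Q:=\an/\I$ and $U:=\Omega\setminus K$. The sequences $0\to\F_U\to\F\to\F_K\to0$ for $\F=\an$ and $\F=\mathcal Q$ give a commutative diagram with exact rows
\[
\begin{array}{ccccccc}
\Gamma(\Omega,\an)&\to&\Gamma(K,\an)&\overset{\delta}{\to}&H^1(\Omega,\an_U)&\to&H^1(\Omega,\an)=0\\
\downarrow&&\downarrow&&\downarrow\\
\Gamma(\Omega,\mathcal Q)&\to&\Gamma(K,\mathcal Q)&\overset{\delta}{\to}&H^1(\Omega,\mathcal Q_U).
\end{array}
\]
The sequence $0\to\I_U\to\an_U\to\mathcal Q_U\to0$ is exact, and $H^2(\Omega,\I_U)=0$ by Lemma \ref{van}. So the third vertical arrow is surjective. Hence there is $G\in\Gamma(K,\an)$ whose image $G(x)$ satisfies $\delta(G(x))=\delta(\phi)$. Then $\phi-G(x)$ is the restriction of some $u\in\Gamma(\Omega,\mathcal Q)=\an(A)$. Sections of a sheaf over a closed subset of $\Omega$ are germs of sections on its neighborhoods, so this is the assertion.
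\end{proof}

\section{Construction of ambient manifolds}\label{s4}

We now merge two embeddings into one.

\begin{thm}\label{merge}
Let $X=A\cup B$ be an open covering of an $\omega$-space and let $x:A\to\R^a$, $y:B\to\R^b$ be embeddings. Let $C\subset A$ be closed in $X$. There is a closed embedding $e:X\to M$ in a real analytic manifold of dimension $a+b$. Moreover, there is an analytic diffeomorphism $\varphi$ from a neighborhood of $x(C)\times\{0\}$ in $\R^{a+b}$ onto an open subset of $M$ such that $e=\varphi(x,0)$ near $C$.
\end{thm}

The following lemma takes care of the Hausdorff property. It will be used three times.

\begin{lem}\label{glue}
Let $S=S_1\cup S_2$ be an open covering of a topological space. Let $t:S\to\R$ be continuous and let $c<d$ satisfy $\{t\leq d\}\subset S_1$ and $\{t\geq c\}\subset S_2$. Put $K:=\{c\leq t\leq d\}$. Suppose we are given:
\begin{itemize}
\item homeomorphisms $e_i$ of $S_i$ onto closed subsets of real analytic (resp.\ complex) manifolds $N_i$ of the same dimension, for $i=1,2$;
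\item an isomorphism $\theta:W_1\to W_2$ between open neighborhoods of $e_1(K)$ and $e_2(K)$ such that $\theta\circ e_1=e_2$ on an open neighborhood $W\subset S_1\cap S_2$ of $K$;
\item a continuous function $t_1:N_1\to\R$ with $t_1\circ e_1=t$ (one exists by Tietze's theorem).
\end{itemize}
Then there are open sets $M_i\subset N_i$, with $\{t_1<c\}\subset M_1$, that glue along a restriction of $\theta$ to a manifold $M$. The maps $e_1|_{\{t<d\}}$ and $e_2|_{\{t>c\}}$ define a homeomorphism $e$ of $S$ onto a closed subset of $M$, and
\[
e^{-1}(M_1)=e_1^{-1}(M_1)=\{t<d\},\qquad e^{-1}(M_2)=e_2^{-1}(M_2)=\{t>c\}.
\]
\end{lem}
\begin{proof}
Choose an open neighborhood $P$ of the closed set $e_2(K)$ whose closure in $N_2$ lies in $W_2\setminus e_2(S_2\setminus W)$. The functions $t_1\circ\theta^{-1}$ on $\overline P$ and $t\circ e_2^{-1}$ on $e_2(S_2)$ agree where both are defined. So they have a common continuous extension $t_2:N_2\to\R$. Put
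\[
M_1:=\{t_1<c\}\cup(\theta^{-1}(P)\cap\{t_1<d\}),\qquad M_2:=\{t_2>d\}\cup(P\cap\{t_2>c\}).
\]
Then $\theta$ maps $M_1\cap\{t_1>c\}$ onto $M_2\cap\{t_2<d\}$, and we glue along these open sets.

The functions $t_i$ define a continuous function $\bar t$ on the resulting space $M$, with $M_1=\{\bar t<d\}$ and $M_2=\{\bar t>c\}$. Two points of $M$ either have different values of $\bar t$ or lie in the same $M_i$. Hence $M$ is Hausdorff. As $e_2(K)\subset P$, we have $e_1^{-1}(M_1)=\{t<d\}$ and $e_2^{-1}(M_2)=\{t>c\}$. So $e$ is well defined and $\bar t\circ e=t$, which gives the formulas for $e^{-1}(M_i)$. Over each $M_i$ the map $e$ is a homeomorphism onto a closed subset, so the same holds over $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{merge}]
Let $\Omega_A\subset\R^a$ and $\Omega_B\subset\R^b$ be open sets in which $x(A)$ and $y(B)$ are closed. Choose a continuous function $t:X\to[0,3]$ equal to $0$ on $C\cup(X\setminus B)$ and to $3$ on $X\setminus A$. The closed set $K:=\{1\leq t\leq2\}$ lies in $A\cap B$ and does not meet $C$.

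Apply Theorem \ref{split} componentwise, on $A$ with the closed set $K\cup C$ and on $B$ with the closed set $K$. We obtain $u\in\an(A)^b$, $v\in\an(B)^a$ and analytic maps $G:V_A\to\R^b$, $H:V_B\to\R^a$, defined on open neighborhoods $V_A\subset\Omega_A$ of $x(K\cup C)$ and $V_B\subset\Omega_B$ of $y(K)$, such that
\[
u+G(x)=y\ \text{ and }\ v+H(y)=x\ \text{ near }K,\qquad u+G(x)=0\ \text{ near }C.
\]
The graphs
\[
e_1:=(x,u):A\to N_1:=\Omega_A\times\R^b,\qquad e_2:=(v,y):B\to N_2:=\R^a\times\Omega_B
\]
are closed embeddings. The shears $\alpha(\xi,\eta):=(\xi,\eta+G(\xi))$ and $\beta(\xi,\eta):=(\xi+H(\eta),\eta)$ are analytic automorphisms of $V_A\times\R^b$ and $\R^a\times V_B$, respectively. Near $K$ we have
\[
\alpha(e_1)=(x,y)=\beta(e_2).
\]
Thus $\theta:=\beta^{-1}\circ\alpha:\alpha^{-1}(V_A\times V_B)\to\beta^{-1}(V_A\times V_B)$ is an analytic diffeomorphism with $\theta(e_1)=e_2$ near $K$.

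Lemma \ref{glue} provides $M$ and $e$. As $\theta(e_1)=e_2$ is an equality of morphisms, $e$ is an analytic map, and it is a closed embedding. Near $C$ we have $e=e_1=\alpha^{-1}(x,0)$, so we take for $\varphi$ a restriction of $\alpha^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main3}(i) and \ref{main1}]
Suppose $\edim_pX\leq N$ for all $p$. Then $X$ is covered by open sets that embed in $\R^N$. It is a countable union of compact subsets of these, so its covering dimension is at most $N$. By Ostrand's theorem \cite{O} the covering has an open refinement that is the union of $N+1$ families, each made of pairwise disjoint sets.

Each family is countable, and its union embeds in $\R^{N+1}$: send its $j$-th member into $\R^N\times\{j\}$. So $X$ is the union of $N+1$ open sets that embed in Euclidean spaces. By Theorem \ref{merge} and (G), a union of two such open sets has a closed embedding in a Euclidean space. Induction gives Theorem \ref{main3}(i). Theorem \ref{main1} follows by the last paragraph of \S\ref{calc}.
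\end{proof}

\section{Enlarging an embedding}\label{s5}

If the embedding dimension is unbounded, the merging process does not stop. To pass to a limit we need estimates on complex domains of fixed size. Let $\B_r$ be the closed ball of radius $r$ and center $0$ in $\C^D$. We write $z$ for complex points and $\xi$ for real ones.

A \emph{stage} of an $\omega$-space $X$ is a triple $(A,x,r)$, where $A\subset X$ is open, relatively compact and possibly empty, $r\geq2$, and $x$ is a closed embedding of $A$ in the ball $\{|\xi|<r+1\}$ of some $\R^m$ with $m\geq1$.

\begin{thm}\label{step}
Let $(A,x,r)$ be a stage, let $L\subset X$ be compact and let $0<\eps<1$. There exist a stage $(A',x',r')$, with $m'\geq m$ and $r'\geq r+1$, and a real holomorphic map $\Psi:\{z\in\C^m:|z|<r\}\to\C^{m'}$ such that:
\begin{itemize}
\item[(i)] $A\cup L\subset\{p\in A':|x'(p)|<r'-1\}$.
\item[(ii)] $|\Psi(z)-z|<\eps$ for all $z$, and $x'=\Psi(x)$ on $\{|x|<r\}$.
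\item[(iii)] $|x'|>r-1$ on $A'\setminus\{|x|<r\}$.
\end{itemize}
\end{thm}

We first prove a lemma about manifolds. Its Step 2 is the usual construction of Stein neighborhoods for the union of a holomorphically convex set and a totally real one, compare \cite{HW} and \cite[Ch.\,3]{F}.

\begin{lem}\label{ball}
Let $M$ be a real analytic manifold that contains the ball $\{|\xi|<R\}\subset\R^D$ as an open subset. Let $0<r<R$ and let $K\subset M$ be compact. There is an open neighborhood $M'$ of $K\cup\{|\xi|\leq r\}$ with the following properties. Let $\mathcal R$ be the algebra of analytic functions on $M'$ whose germ along $\{|\xi|\leq r\}$ extends holomorphically to a neighborhood of $\B_r$. Then for each $\eps>0$:
\begin{itemize}
\item[(i)] There is an embedding $E:M'\to\R^Q$, with $Q\geq D$ and components in $\mathcal R$, such that $|E(z)-z|<\eps$ on $\B_r$.
\item[(ii)] If $T_0,T_1\subset M'$ are compact and $T_1$ does not meet $T_0\cup\{|\xi|\leq r\}$, there is $h\in\mathcal R$ with $|h|<\eps$ on $T_0\cup\B_r$ and $h>1/\eps$ on $T_1$.
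\end{itemize}
\end{lem}
\begin{proof}
\textsc{Step 1.} \emph{A complexification that contains $\B_r$.} Let $S$ be the space obtained by attaching $\B_r$ to $M$ along $\{|\xi|\leq r\}$. Define the continuous function $t$ as $|z|$ on $\B_r\cup\{|\xi|<R\}$ and as $R$ elsewhere. The set $S_1:=\{t<R\}$ is closed in $N_1:=\{|z|<R\}$. The set $S_2:=\{t>r\}$ is a real analytic manifold, and we let $N_2$ be a complexification of it. By (WB) the identity of the shell $S_1\cap S_2$ extends to a biholomorphism $\theta$.

Apply Lemma \ref{glue} with $t_1=|z|$ and $r<c<d<R$. We get a complexification $Y$ of $M$ that contains the complex ball $\{|z|<c\}$ as an open set, and $M$ meets this ball in its real points. Enlarge $K$ so that it contains $\{|\xi|\leq c\}$, and put $Z:=\B_r\cup K$.

\textsc{Step 2.} \emph{$Z$ has a Stein neighborhood $Y'$ in which $\B_r$ is holomorphically convex.} Fix $r<s_0<s_1<s_2<s_3<c$ and choose smooth functions on $Y$ as follows:
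\begin{itemize}
\item $\chi:Y\to[0,1]$ equals $1$ on $\B_{s_1}$ and has support in $\{|z|<s_2\}$.
\item $b\geq0$ has zero set $K$.
\item $u_0$ equals $|z|^2$ on $\B_{s_3}$ and is $>r^2$ outside $\B_r$.
\item $\tau\geq0$ has zero set $M$, is strictly plurisubharmonic near $M$ and equals $|\mathrm{Im}\,z|^2$ on $\B_{s_3}$. It is obtained by patching the functions $|\mathrm{Im}\,z|^2$ of local charts, and the constant $1$ off $M$, with a partition of unity.
\end{itemize}
Put $u:=u_0+\lambda(1-\chi)\tau$. As $\tau$ vanishes to second order on $M$, the Levi form of $u$ at points of $M$ is $\mathcal Lu_0+\lambda(1-\chi)\mathcal L\tau$. Hence $u$ is strictly plurisubharmonic near $Z$ if $\lambda>0$ is large. Also $\{u\leq r^2\}=\B_r$.

The union of a conjugation invariant polynomially convex compact set and a compact subset of $\R^D$ is polynomially convex \cite{SC}. A polynomially convex compact set is the zero set of a smooth non-negative plurisubharmonic function on $\C^D$ \cite[Thm.\,1.3.8]{St}. Let $\rho_0$ be such a function for $\B_r\cup\{|\xi|\leq c\}$. It vanishes together with its differential on $\{|\xi|\leq c\}$. After scaling it we may therefore assume $\rho_0\leq|\mathrm{Im}\,z|^2=\tau$ on $\B_{s_3}$.

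Fix $\delta>0$ so small that $\sigma:=\tau+\delta(b-\chi)$ is strictly plurisubharmonic near $K$, and define
\[
\rho:=\begin{cases}
\rho_0&\text{on }\{|z|<s_1\},\\
\max\{\rho_0,\sigma\}&\text{on }\{s_0<|z|<s_3\},\\
\sigma&\text{on }Y\setminus\B_{s_2}.
\end{cases}
\]
On the compact set $Z\cap\{s_0\leq|z|\leq s_1\}$ we have $\sigma=-\delta<0$. On $\{s_2<|z|<s_3\}$ we have $\sigma\geq\tau\geq\rho_0$. So on a small neighborhood of $Z$ the function $\rho$ is well defined, continuous and plurisubharmonic. It is non-negative there and its zero set is $Z$.

Let $U$ be a relatively compact open neighborhood of $Z$ such that $\rho$ and $u$ have the above properties near $\overline U$. Take $\eta>0$ with $\rho>\eta$ on $\partial U$, and put $Y':=U\cap\{\rho<\eta\}$. Then $u+1/(\eta-\rho)$ is a continuous strictly plurisubharmonic exhaustion of $Y'$, so $Y'$ is Stein \cite{N}. On a Stein manifold holomorphic and plurisubharmonic hulls coincide. Hence $\B_r=\{u\leq r^2\}$ is holomorphically convex in $Y'$.

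\textsc{Step 3.} \emph{Conclusion.} Put $M':=M\cap Y'$. If $f$ is holomorphic on $Y'$, then $\mathrm{Re}\,f|_{M'}\in\mathcal R$, with extension $\frac12(f(z)+\overline{f(\bar z)})$. By the Oka--Weil theorem there are holomorphic functions $f_1,\dots,f_D$ on $Y'$ arbitrarily close to $z_1,\dots,z_D$ on $\B_r$. Let $J$ be a holomorphic embedding of the Stein manifold $Y'$ in a complex affine space. For small $\kappa>0$ the map
\[
E:=(\mathrm{Re}\,f_1,\dots,\mathrm{Re}\,f_D,\ \kappa\,\mathrm{Re}\,J,\ \kappa\,\mathrm{Im}\,J)|_{M'}
\]
satisfies (i).

For (ii), let $p\in T_1$. By Step 2 there is $g\in\mathcal R$ with $g(p)=1$ and $|g|\leq1/2$ on $\B_r$. Then $\mathrm{Re}\,(1-g)^2\geq1/8$ on $\B_r$. For $\mu>0$ consider
\[
w_p:=\exp\Big(-\mu(1-g)^2-\sum_i(E_i-E_i(p))^2\Big)\in\mathcal R.
\]
We have $w_p(p)=1$ and $0<w_p<1$ on $M'\setminus\{p\}$. If $\mu$ is large, $|w_p|<1$ on $\B_r$. Choose $\nu_p$ with $\max_{T_0\cup\B_r}|w_p|<\nu_p<1$. Finitely many of the sets $\{w_p>\nu_p\}$ cover $T_1$. The corresponding sum $h:=\sum_p(w_p/\nu_p)^k$ satisfies (ii) for large $k$.
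\end{proof}

\begin{proof}[Proof of Theorem \ref{step}]
Put $L_1:=\overline A\cup L$. Choose a compact neighborhood $L_2$ of $L_1$ and a relatively compact open set $B\supset L_2$. By Theorem \ref{main3}(i), $B$ embeds in a Euclidean space. Apply Theorem \ref{merge} to $B=A\cup B$ and $C:=\{|x|\leq r+\frac34\}$. We get a closed embedding $e_0:B\to M_0$ in a manifold of some dimension $D\geq m$, with $e_0=\varphi(x,0)$ near $C$.

Define $t:B\to\R$ as $|x|$ on $A$ and as $r+1$ elsewhere. It is continuous, because $\{|x|\leq s\}$ is compact for $s<r+1$. Apply Lemma \ref{glue} to
\[
(x,0):A\to\{\xi\in\R^D:|\xi|<r+1\}\quad\text{and}\quad e_0:B\to M_0,
\]
with $\theta$ a restriction of $\varphi$, $t_1=|\xi|$, $c=r+\frac12$ and $d=r+\frac34$. This embeds $B$ in a manifold $M$ that contains the ball $\{|\xi|<c\}$. The part of $B$ in this ball is $\{|x|<c\}$, and there the embedding is $(x,0)$. We regard $B$ as a subspace of $M$ and apply Lemma \ref{ball} with $K=L_2$.

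Take an embedding $E$ with $|E(z)-z|<\eps/3$ on $\B_r$. The compact set
\[
T:=\{p\in L_2\setminus\{|x|<r\}:\ |E(p)|\leq r-1\}
\]
does not meet $\{|\xi|\leq r\}$, since $|E|>r-1$ on $\{|\xi|=r\}$. Choose successively:
\begin{itemize}
\item $h_1\in\mathcal R$ with $|h_1|<\eps/3$ on $\B_r$ and $h_1>r$ on $T$;
\item $r'\geq r+1$ with $|(E,h_1)|<r'-2$ on $L_1$;
\item $h_2\in\mathcal R$ with $|h_2|<\eps/3$ on $L_1\cup\B_r$ and $h_2>r'+1$ on the boundary of $L_2$ in $X$.
\end{itemize}
The last choice is possible because that boundary does not meet $L_1$, which contains $B\cap\{|\xi|\leq r\}$.

Put $x':=(E,h_1,h_2)$ and $A':=\{p\in L_2:|x'(p)|<r'+1\}$. The set $A'$ lies in the interior of $L_2$, so it is open. For $s<r'+1$ the sets $A'\cap\{|x'|\leq s\}$ are compact. Hence $(A',x',r')$ is a stage. Let $\Psi$ be the holomorphic extension of $(E,h_1,h_2)$, restricted to the open ball of radius $r$ in $\C^m\subset\C^D$. Properties (i)--(iii) hold by construction.
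\end{proof}

\section{Proofs of the remaining main results}\label{s6}

\subsection{Proof of Theorem \ref{main3}(ii)}
Start from a stage with $A_0=\varnothing$. Apply Theorem \ref{step} repeatedly, with $\eps_k:=2^{-k-2}$ and with $L$ running through a compact exhaustion of $X$. We obtain stages $(A_k,x_k,r_k)$ with $r_k\to\infty$, and maps $\Psi_k:\Delta_k\to\Delta_{k+1}$, where $\Delta_k$ is the open ball of radius $r_k$ in $\C^{m_k}$. The open sets $U_k:=\{|x_k|<r_k\}$ increase and cover $X$, and so do the sets $\{|x_k|<r_k-1\}$.

As $j\to\infty$, the compositions $\Psi_j\circ\dots\circ\Psi_k$ converge uniformly to a real holomorphic map $\Phi^k:\Delta_k\to\ell^2_\C$. It satisfies
\[
\Phi^k=\Phi^{k+1}\circ\Psi_k,\qquad\|\Phi^k(z)-z\|\leq\tfrac12.
\]
So the formulas $F:=\Phi^k(x_k)$ on $U_k$ define an analytic map $F:X\to\ell^2$.

By Cauchy's estimates, the differential of $z\mapsto\Phi^k(z)-z$ has norm at most $1/2$ on $\{|z|<r_k-1\}$. Hence $\Phi^k$ is an injective immersion on this ball, and $F$ is an injective immersion on $\{|x_k|<r_k-1\}$. As $k$ is arbitrary, the same holds on $X$.

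Finally, Theorem \ref{step}(iii) gives $\|F\|\geq r_j-2$ on $U_{j+1}\setminus U_j$. Thus $\|F\|\geq r_k-2$ outside the relatively compact set $U_k$, and $\|F\|^2$ is proper.\qed

\subsection{Proof of Theorem \ref{main2}}
We use Whitney's general position argument \cite{W}. Let $F$ be as in Theorem \ref{main3}(ii). For $c=(c_1,\dots,c_q)\in(\ell^2)^q$ define the analytic map
\[
f_c:=\big(\|F\|^2+\langle c_1,F\rangle,\ \langle c_2,F\rangle,\dots,\langle c_q,F\rangle\big):X\to\R^q.
\]
Its first component is proper, so $f_c$ is proper. We show that it has the other required properties for all $c$ outside a meagre set.

\textsc{Step 1.} \emph{Let $P$ be a smooth manifold with $\dim P<q$, and let $\gamma:P\to\R^q$ and $\nu:P\to\ell^2\setminus\{0\}$ be smooth. The set of those $c$ for which $\Gamma_c:=\gamma+(\langle c_j,\nu\rangle)_{j=1}^q$ has a zero is meagre.}

Cover $P$ by countably many compact sets $P'$, on each of which some coordinate $\nu_i$ has no zero. The set of those $c$ for which $\Gamma_c$ has a zero in $P'$ is closed. Given $c$ and $s\in\R^q$, add $s_j$ to the $i$-th coordinate of each $c_j$. This replaces $\Gamma_c$ by $\Gamma_c+\nu_is$. The new map has a zero in $P'$ only if $s\in-(\Gamma_c/\nu_i)(P')$, which is a null set because $\dim P<q$. So our closed set has empty interior.

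\textsc{Step 2.} \emph{Charts and strata.} Let $p\in X$ and $e:=\edim_pX$. By Lemma \ref{local} a neighborhood $U$ of $p$ is an analytic subset of an open set $\Omega\subset\R^e$. After shrinking, $F|_U$ is the restriction of a real holomorphic map $\Phi$ defined near $\Omega$. As $T_pX=\R^e$, we may also assume that $d\Phi$ is injective at each point of $\Omega$. Replacing $F$ by $\Phi$ in the definition of $f_c$ extends $f_c|_U$ to $\Omega$.

Choose countably many of these charts that cover $X$, in such a way that those with $e\leq q-n+1$ cover all points of embedding dimension at most $q-n+1$. Stratify each chart into countably many analytic manifolds of dimension at most $n$, so that the strata of dimension $n$ are open in $X$ \cite{Lo}.

\textsc{Step 3.} \emph{Injectivity.} For two strata $S,S'$ of any of the charts, let $P:=\{(p,p')\in S\times S':p\neq p'\}$. Then $\dim P\leq2n<q$. The map $f_c(p)-f_c(p')$ has the form of Step 1, with $\nu=F(p)-F(p')\neq0$. So $f_c$ is injective for $c$ outside a meagre set.

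\textsc{Step 4.} \emph{Injectivity of the differential.} Let $S$ be a stratum of a chart with $e\leq q-n+1$. If $\dim S=n$, let $P$ be its unit tangent bundle, which has dimension $2n-1$. If $\dim S<n$, let $P:=S\times\mathbb S^{e-1}$, which has dimension at most $n+e-2\leq q-1$. In both cases $P$ contains all pairs $(p,v)$ with $p\in S$ and $v$ a unit vector of $T_pX$. The map $(p,v)\mapsto d_pf_c(v)$ has the form of Step 1, with $\nu=d_p\Phi(v)\neq0$.

Only countably many manifolds $P$ occur, so Baire's theorem gives the required $c$. For the last assertion of the theorem, note that a proper injective immersion is a closed embedding, and use \S\ref{calc}.\qed

\begin{examples}\label{sharp}
(i) The union of the coordinate $n$-planes of $\R\mathbb P^{2n+2}$ is a variety of dimension $n$ that contains the $n$-skeleton of a $(2n+2)$-simplex. By the van Kampen--Flores theorem it has no injective continuous map to $\R^{2n}$.

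(ii) Let $n\geq2$, $N\geq2n-2$ and $k:=n-1$. On the torus $T:=(\R\mathbb P^1)^k$ take the bundle $V:=L_1\oplus\dots\oplus L_{N-k}$, where $L_i$ is the M\"obius bundle of the $i$-th factor for $i\leq k$ and is trivial for $i>k$. The variety $X:=\bigcup_iL_i\subset V$ has dimension $n$ and embedding dimension at most $N$. Along $T$ its Zariski tangent spaces form the bundle $TT\oplus V$, of rank $N$. An immersion $X\to\R^q$ gives this bundle a complement of rank $q-N$ in a trivial bundle. The total Stiefel--Whitney class of the complement is $\prod_{i\leq k}(1+w_1(L_i))$, which is non-zero in degree $k$. Hence $q\geq n+N-1$.
\end{examples}

\section{An application: Theorems A and B on $\omega$-spaces}\label{s7}

Since local models may be given by arbitrary ideals, a sheaf of finite type can be absorbed into the structure sheaf, by Nagata's idealization. This extends Cartan's theorems \cite{C} to all real analytic varieties.

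\begin{cor}
Let $X$ be an $\omega$-space and let $\F$ be an $\an_X$-module of finite type. Then every stalk of $\F$ is generated by global sections, and $H^k(X,\F)=0$ for each $k\geq1$.
\end{cor}

The sheaf of ideals of a non-coherent analytic set is not of finite type, so there is no conflict with the non-vanishing of its first cohomology group found in \cite{FG}.

\begin{proof}
Let $\E$ be an $\an_X$-module of finite type. Make $\an_X\oplus\E$ a sheaf of rings by setting $\E^2=0$. We claim: \emph{$X[\E]:=(X,\an_X\oplus\E)$ is an $\omega$-space.} Indeed, let $x$ be a chart with ambient space $\Omega$, on which $\E$ has generators $\sigma_1,\dots,\sigma_b$. Then
\[
G(\xi,\eta)\mapsto G(x,0)+\sum_j\frac{\partial G}{\partial\eta_j}(x,0)\,\sigma_j
\]
is a surjective homomorphism of sheaves of rings from $\an_{\Omega\times\R^b}$ onto the direct image of $\an_X\oplus\E$ under $(x,0)$.

By Theorem \ref{main3}(ii) there is an immersion $F:X[\E]\to\ell^2$. Write $F_i=f_i+s_i$ with $f_i\in\an(X)$ and $s_i\in\E(X)$. The cotangent space of $X[\E]$ at $p$ is $\m_p/\m_p^2\oplus\E_p/\m_p\E_p$. So the $s_i$ span $\E_p/\m_p\E_p$, and they generate $\E_p$ by Nakayama's lemma. Taking $\E=\F$ proves the first assertion.

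By Lemma \ref{van} it remains to show that $H^1(X,\F)=\operatorname{Ext}^1_{\an_X}(\an_X,\F)$ vanishes. Consider an extension
\[
0\to\F\to\E\overset{\pi}{\to}\an_X\to0.
\]
It splits locally, so $\E$ is of finite type. Take $F$ and $s_i$ as above and put $g_i:=\pi(s_i)$. As the $s_i$ generate $\E$, the $g_i$ have no common zero.

Locally $F=\Phi(a+\sigma)$, where $a$ and $\sigma$ are tuples of sections of $\an_X$ and $\E$. The uniqueness statement in \S\ref{calc} gives $\Phi_i(a+\sigma)=\Phi_i(a)+\sum_j\partial_j\Phi_i(a)\sigma_j$. Therefore
\[
s_i=\sum_j\partial_j\Phi_i(a)\,\sigma_j,\qquad g_i=\sum_j\partial_j\Phi_i(a)\,\pi(\sigma_j).
\]
Hence $(s_i)$ and $(g_i)$ are analytic maps $X[\E]\to\ell^2$. By \S\ref{hilb} they have a globally defined scalar product $s$. Locally
\[
s=\sum_{j,l}\langle\partial_j\Phi,\partial_l\Phi\rangle(a)\,\pi(\sigma_j)\,\sigma_l,
\]
so $s\in\E(X)$, and the value of $\pi(s)$ at each point $p$ is $\sum_ig_i(p)^2>0$. Thus $\pi(s)$ is a unit and $s/\pi(s)$ splits the extension.
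\end{proof}

\end{document}
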